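\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\splin}{\mathrm{SL}_2(\mathbb{R})}

\title{Teichm\"uller Discs with Large Forni Subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
A Teichm\"uller disc has completely degenerate Kontsevich-Zorich spectrum exactly when its Forni subspace has codimension two. We treat every codimension. We prove that the Forni subspace of a Teichm\"uller disc in genus $g$ has dimension at most $2\lfloor 2g/3\rfloor+2$, and that this is attained for every $g\equiv 4 \pmod 6$. Thus codimension $2k$ forces $g\leq 3k+3$, where the known bound was $g\leq 6k$. The proof applies to every non-isotrivial family of curves. It shows that the flat unitary summand of the Hodge bundle has rank at most $2g/3+1$, which improves Xiao's bound $(5g+1)/6$ and is sharp for every $g\equiv 1\pmod 3$.
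\end{abstract}

\section{Introduction}

The Lyapunov exponents $1=\lambda_1\geq\cdots\geq\lambda_g\geq 0$ of the Kontsevich-Zorich cocycle \cite{KZ} measure the growth of the Hodge norm along Teichm\"uller geodesics. Forni \cite{ForniDev} showed that they are all positive for the canonical measures on strata. For other invariant measures they may vanish. The Eierlegende Wollmilchsau in genus three \cite{ForniHand} and the Ornithorynque in genus four \cite{FMZ} have completely degenerate spectrum, $\lambda_2=\cdots=\lambda_g=0$. M\"oller \cite{Moller} proved that there are no other Teichm\"uller curves with this property outside of genus five. Aulicino \cite{Au1} considered arbitrary Teichm\"uller discs in the locus $\mathcal{D}_g(1)$ where the derivative of the period matrix has rank one. He classified them for $g\leq 4$, excluded them for $g\geq 13$, and reduced the other genera to a conjecture of M\"oller. The classification was completed in \cite{Au2} and, with computer assistance, by Aulicino and Norton \cite{AN}: only the two examples occur.

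This is the first case of a more general problem. For a Teichm\"uller disc $\cT$, let $\cF(\cT)\subset H^1(X,\mathbb{R})$ be the space of classes whose Hodge norm is constant along $\cT$. We call it the \emph{Forni subspace} of $\cT$. It contains the Forni subspace of the orbit closure in the sense of Avila, Eskin and M\"oller \cite{AEM}. Its codimension is an even number $2k$, and by Forni's variational formula \cite{ForniDev} we have $k=1$ if and only if $\cT\subset\mathcal{D}_g(1)$. How large can the genus be for a given $k$? The formula of Eskin, Kontsevich and Zorich \cite{EKZ} gives $k\geq\lambda_1+\cdots+\lambda_g>(g-1)/6$, that is, $g\leq 6k$. Genus three was settled in \cite{ABN}, but we know of no better general bound for $k\geq 2$. We show that the correct slope is three.

\begin{theorem}\label{MainDisc}
Every Teichm\"uller disc $\cT$ in genus $g\geq 2$ satisfies
$$\dim\cF(\cT)\leq 2\lfloor 2g/3\rfloor+2 .$$
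Equivalently, if $\cF(\cT)$ has codimension $2k$, then $g\leq 3k+3$. For every $g\equiv 4\pmod 6$ there is a Teichm\"uller curve for which the displayed inequality is an equality.
\end{theorem}

For example, if an ergodic $\splin$-invariant probability measure has $\lambda_3=0$, then $g\leq 9$, cf. Corollary \ref{TwoExponents}. Theorem \ref{MainDisc} is a special case of a statement that involves no flat geometry.

\begin{theorem}\label{MainFamily}
Let $\{X_\tau\}$ be a non-isotrivial holomorphic family of compact Riemann surfaces of genus $g\geq 2$ over a disc. Identify the spaces $H^1(X_\tau,\CC)$ by parallel transport. Then
$$\dim\bigcap_\tau H^{1,0}(X_\tau)\leq \frac{2g}{3}+1 .$$
The integer part of this bound is attained for every $g\geq 4$ with $g\equiv 1\pmod 3$.
\end{theorem}

In particular, the relative irregularity $q_f$ and the unitary rank $u_f$ of a non-isotrivial fibered surface satisfy $q_f\leq u_f\leq 2g/3+1$, cf. Corollary \ref{Fibrations}. The general bound here has been $(5g+1)/6$, due to Xiao \cite{Xiao} for $q_f$; see \cite[Section 1]{GST} for $u_f$. Barja, Gonz\'alez-Alonso and Naranjo \cite{BGN} proved that $q_f\leq g-\operatorname{Cliff}(X_\tau)$. Gonz\'alez-Alonso, Stoppino and Torelli \cite{GST} extended this to $u_f$ and asked what happens for curves of non-general Clifford index. The extremal examples are well-known cyclic covers \cite{Moller,FMZ,CD,Lu}, so the new content of both theorems is the upper bound.

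The examples have $g=3k+1$. We do not decide whether $g=3k+2$ or $g=3k+3$ can occur. In particular, for $k=1$ our argument gives $g\leq 6$, and genera five and six are excluded only by the papers cited above. Nor do we bound the zero exponents that lie outside the Forni subspace.

We work in the framework of \cite{GA,BGN,PT,GST}. Constant holomorphic classes lift to closed one-forms on the total space of the family. These are sections of a rank two bundle $\cE$ on the fiber, and a line subbundle of $\cE$ determines a divisor supporting the deformation. Those papers apply Clifford's theorem to this divisor. We add two ingredients. If $\cE$ is semistable, we multiply its sections by those of a maximal line subbundle and count as in Castelnuovo's genus bound, cf. Proposition \ref{Semistable}. If $\cE$ is unstable, we show that the Gauss-Manin connection lowers the order of vanishing along the supporting divisor by a fixed amount. As a result the closed forms can occupy only a small part of every other step of a filtration of $H^0(K)$, cf. Lemma \ref{Lowering}. We exploit this in Propositions \ref{Birational}, \ref{Descending} and \ref{NotDescending}, and assemble the proof in Section \ref{MainSect}.

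\section{Preliminaries}

\subsection{The Forni Subspace}

\begin{lemma}\label{ForniLemma}
In a holomorphic family over a disc, a real class $c$ has constant Hodge norm if and only if its $(1,0)$-part is constant. Hence $\dim_{\mathbb{R}}\cF(\cT)=2\dim_\CC\bigcap_\tau H^{1,0}(X_\tau)$.
\end{lemma}

\begin{proof}
Write $c=\alpha+\bar\alpha$ with $\alpha\in H^{1,0}(X_\tau)$, and let $Q(a,b)=i\int a\wedge b$. Since $H^{0,1}$ varies antiholomorphically, $s=\partial_\tau\alpha=-\partial_\tau\bar\alpha$ has type $(0,1)$. Differentiating $Q(s,\bar\alpha)=0$ and $Q(\bar s,\alpha)=0$ gives
$$\partial_{\bar\tau}\partial_\tau Q(\alpha,\bar\alpha)=Q(\partial_{\bar\tau}s,c)=2Q(\bar s,s).$$
If the norm is constant, then $s=0$ and $\partial_{\bar\tau}\alpha=-\bar s=0$. The converse is clear.
\end{proof}

\subsection{Closed Forms on the Generic Fiber}

Let $\KK$ be the field of convergent Puiseux series in $\tau$. It is algebraically closed, and the constants of $d/d\tau$ on $\KK$ are $\CC$. A family of curves over a disc has a generic fiber $X$, which is a smooth projective curve over $\KK$. Conversely, a curve over $\KK$, with finitely many functions, divisors and maps, spreads out to a family over some small disc. We call $X$ \emph{constant} if it is obtained from a complex curve by extension of scalars. The generic fiber of a non-isotrivial family is not constant. From now on dimensions are taken over $\KK$ unless we say otherwise. We write $K$ for the canonical class, $F=\KK(X)$, and $h(L)=\dim H^0(X,L)$.

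Each $t\in F\setminus\KK$ gives coordinates $(t,\tau)$ on the total space and commuting derivations $\partial_t,\partial_\tau$ of $F$. A rational one-form on the total space is
$$\alpha=A\,dt+B\,d\tau,\qquad A,B\in F .$$
It is \emph{closed} if $\partial_\tau A=\partial_tB$, and its \emph{restriction} to $X$ is $A\,dt$. Let $\cE$ be the rank two bundle on $X$ generated near a point $p$ by $dx$ and $d\tau$, where $x$ is a local parameter at $p$. Thus
$$0\to\cO\,d\tau\to\cE\to K\to 0 ,$$
and we identify $\det\cE$ with $K$ by dropping $d\tau$.

\begin{definition}
Let $U$ be a $\CC$-linear complement of $\KK\,d\tau$ in the space of closed global sections of $\cE$. Let $u=u(X)=\dim_\CC U$ and $k=g-u$. Let $U_\KK$ be the $\KK$-span of $U$, and $W=U_\KK\oplus\KK\,d\tau$.
\end{definition}

Closed forms have constant periods. Hence a $\CC$-basis of $U$ restricts to $\KK$-independent forms on $X$, and we may regard $U_\KK$ as a $u$-dimensional subspace of $H^0(K)$. Neither this subspace nor $W$ depends on the choice of $U$. For $\alpha=\sum c_j\alpha_j$ with $c_j\in\KK$ and $\alpha_j\in U$, put $\nabla\alpha=\sum c_j'\alpha_j$. Then $d\alpha=d\tau\wedge\nabla\alpha$, so
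\begin{equation}\label{GM}
(\nabla\alpha)|_X=(\partial_\tau A-\partial_tB)\,dt .
\end{equation}

Let $\pi:X\to Y$ be a covering of degree $n$ and let $F_0=\KK(Y)$. Taking $t\in F_0$, define $\tr\alpha=\tr(A)\,dt+\tr(B)\,d\tau$. The trace preserves closedness and regularity. Therefore we may choose
$$U=U_Y\oplus U',$$
where $U_Y$ is pulled back from $Y$, $\dim_\CC U_Y=u(Y)$, and $U'$ consists of forms of trace zero. The use of the trace goes back to the hyperelliptic case \cite{Cai}. If $H$ is a $\KK$-subspace of an $F_0$-vector space, its \emph{rank} $\rk H$ is the $F_0$-dimension of its span.

The next lemma is the Castelnuovo-de Franchis theorem in the local form of \cite{GST}.

\begin{lemma}\label{CdF}
Let $X$ be non-constant of genus $g\geq 2$. If $\alpha_1,\ldots,\alpha_s$ are closed sections of $\cE$ with independent restrictions and $\alpha_i\wedge\alpha_j=0$ for all $i,j$, then $s\leq(g+1)/2$.
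\end{lemma}

\begin{proof}
Assume $s\geq2$. Let $v$ be the derivation of $F$ that extends $d/d\tau$ and is annihilated by the $\alpha_i$. Put $\varphi=\alpha_2/\alpha_1\notin\KK$. Closedness gives $v(\varphi)=0$, and then $\alpha_i=h_i\,d\varphi$ with $v(h_i)=0$. The constants of $v$ are linearly disjoint from $\KK$ over $\CC$. So $\CC(\varphi,h_1,\ldots,h_s)$ is the function field of a complex curve $C$, and $X$ covers $C_\KK$. The forms $h_i\,d\varphi$ are holomorphic on $C$ because their pullbacks are, so $C$ has genus at least $s$. The covering has degree at least two, and Riemann-Hurwitz gives $g\geq 2s-1$.
\end{proof}

The following lemma is a form of the Atiyah class obstruction, cf. \cite{Beauville}.

\begin{lemma}\label{Residue}
If $L$ is a line bundle of nonzero degree on $X$, then $d\tau$ is not in the image of $H^0(L)\otimes\Hom(L,\cE)\to H^0(\cE)$.
\end{lemma}

\begin{proof}
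For $\alpha\in H^0(\cE)$ and $p\in X$, write $\alpha=A\,dx+B\,d\tau$ with $x$ a local parameter at $p$, and put $\alpha(p)=B(p)$. For $\varphi\in F^*$, the form $(d\varphi/\varphi)\wedge\alpha$ has residue $\operatorname{ord}_p(\varphi)\alpha(p)$ at $p$. By the residue theorem, $\lambda(\alpha)=\sum n_p\alpha(p)$ is the same for all divisors $\sum n_pp$ of $L$. We have $\lambda(d\tau)=\deg L$. For $s\in H^0(L)$ and $\iota\in\Hom(L,\cE)$, computing with the divisor of $s$ gives $\lambda(\iota(s))=0$.
\end{proof}

\subsection{Products of Linear Systems}

We write $VH$ for the span of the products of elements of $V$ and $H$. Both parts of the next lemma are classical.

\begin{lemma}\label{Products}
Let $\dim V=r+1$ and let $H\neq0$ have finite dimension.
\begin{itemize}
\item[(1)] If $V\subset F_0=\KK(Y)$ and $H$ lies in an $F_0$-vector space, then $\dim VH\geq\dim H+r\rk H$.
\item[(2)] Let $V$ be a base point free system of degree $d$ defining a birational map, with $r\geq 2$. Let $\Gamma$ be a general member, and let $H$ be a space of sections of a line bundle. Then $\dim VH\geq\dim H+\dim(VH)|_\Gamma$, and
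$$\dim H|_\Gamma\geq\min(r,\dim H),\qquad \dim(VH)|_\Gamma\geq\min(d,\dim H|_\Gamma+r-1).$$
\end{itemize}
\end{lemma}

\begin{proof}
(1) At a general point of $Y$, the system $V$ has vanishing orders $0,\ldots,r$ and the values of $H$ span a space of dimension $\rk H$. Multiply $\rk H$ elements with independent values by elements of $V$ of orders $0,\ldots,r-1$. Multiply all of $H$ by an element of order $r$. The results are independent.

(2) The multiples of the equation of $\Gamma$ restrict to zero, which gives the first claim. The second holds because $\Gamma$ contains $r$ general points. Let $a=\dim H|_\Gamma$. By the uniform position theorem \cite[Chapter III]{ACGH}, any $a$ points of $\Gamma$ impose independent conditions on $H$, and any $r$ points do so on $V$. So among any $\min(d,a+r-1)$ points of $\Gamma$, some product vanishes at all but a prescribed one.
\end{proof}

\noindent\textbf{Standing assumption.} In Sections \ref{SemistableSect} through \ref{CoverSect}, $X$ is a counterexample of minimal genus to the inequality $3u\leq2g+3$ among non-constant curves of genus at least two. Thus
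\begin{equation}\label{Standing}
3u\geq 2g+4,\qquad\text{equivalently}\qquad u\geq 2k+4 .
\end{equation}
We let $M\subset\cE$ be a line subbundle of maximal degree $e$.

\section{The Semistable Case}\label{SemistableSect}

\begin{proposition}\label{Semistable}
We have $e\geq g$.
\end{proposition}

\begin{proof}
Assume that $e\leq g-1$. Put $H=H^0(\cE)$, $V=H^0(M)$ and $r=\dim V-1$. From $u+1\leq\dim H\leq h(M)+h(K-M)$ and Riemann-Roch, we get
\begin{equation}\label{CliffM}
e\leq 2r+k .
\end{equation}
Since $\dim H\geq 2k+5$, some section of $\cE$ vanishes at $k+2$ points. Hence $e\geq k+2$ and $r\geq1$.

By maximality, no nonzero map $M\to\cE$ has a zero. Two independent maps would therefore give $\cE\cong M\oplus M$, which contradicts Lemma \ref{Residue}. So $h(\cE\otimes M^{-1})=1$. By Serre duality and Riemann-Roch, $h(\cE\otimes M)=2e+1$. Thus
\begin{equation}\label{VH}
\dim VH\leq 2e+1\leq 4r+2k+1 .
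\end{equation}

\emph{Case 1: $V$ defines a birational map.} Its moving part has degree at least $2r$ by Clifford's theorem, so $\dim VV\geq 3r$ by Lemma \ref{Products}(2). Clifford's theorem for $2M$ gives $3r\leq e+1$, so $r\leq k+1$ by (\ref{CliffM}). The image $\bar H$ of $H$ in $H^0(\cE/M)$ has dimension at least $u-r\geq r$. By Lemma \ref{Products}(2) again,
$$\dim VH\geq\dim VV+\dim V\bar H\geq 3r+(u-r)+(2r-1).$$
With (\ref{VH}) this gives $u\leq 2k+2$, contrary to (\ref{Standing}).

\emph{Case 2: the ratios of $V$ generate a subfield $F_0=\KK(Y)$ of index $n\geq2$.} Let $g_Y$ be the genus of $Y$, so that $g_Y\leq(g+1)/2$. Let $d_Y\leq e/n$ be the degree of the moving part of $V$ on $Y$, and let $R=\rk H$. The space $H/V$ embeds in $F_0H/F_0V$, so Lemma \ref{Products}(1) gives $\dim VH\geq\dim VV+(u-r)+(R-1)r$. By (\ref{VH}) and (\ref{Standing}),
$$\dim VV+(R-2)r\leq 4r-3 .$$
As $\dim VV\geq2r+1$, we get $R\leq 3$. If $R=3$, then $\dim VV\leq 3r-3$, and Lemma \ref{Products}(2) on $Y$ gives $d_Y<2r$. The system on $Y$ is then non-special, and $g_Y\leq d_Y-r\leq k/2$ by (\ref{CliffM}).

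Write $U=U_Y\oplus U'$. The spans over $F_0$ of $d\tau$, $U_Y$ and $U'$ are independent. Suppose first that $U'\wedge U'=0$. Then $\dim_\CC U'\leq(g+1)/2$ by Lemma \ref{CdF}. If $U_Y$ or $U'$ is zero, then $u\leq(g+1)/2$. Otherwise $R=3$ and $u\leq k/2+(g+1)/2$, that is, $u\leq 2k+1$. Both conclusions contradict (\ref{Standing}).

Suppose now that $U'\wedge U'\neq0$. Then $U_Y=0$, and $U$ spans an $F_0$-plane $\Pi$. So $\ell=\Pi\wedge\Pi$ is an $F_0$-line of rational one-forms on $X$. Fix $0\neq\alpha\in U$, and let $s=\dim(U_\KK\cap F_0\alpha)$. Then $\alpha\wedge U_\KK$ has dimension $u-s$, and Lemma \ref{Products}(1) gives
$$\dim(\ell\cap H^0(K))\geq\dim\big((U_\KK\cap F_0\alpha)\wedge U_\KK\big)\geq u-1 .$$
If $n=2$, then $\ell$ consists of invariant forms, so $u\leq g_Y+1\leq(g+3)/2$. Let $n\geq 3$. An $F_0$-line meets the sections of a line bundle of degree $\delta\geq 0$ in dimension at most $\delta/3+1$. If restriction to $X$ is not injective on $\Pi$, this gives $u\leq(2g+1)/3$. If it is injective, then the forms in $U_\KK$ whose restriction lies in $\ell$ belong to one $F_0$-line in $\Pi$. They are sections of a line subbundle of $\cE$, which has degree at most $g-1$. Hence
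$$u+(u-1)-g\leq (g-1)/3+1,$$
that is, $6u\leq 4g+5$. Each of these bounds contradicts (\ref{Standing}).
\end{proof}

\section{Vanishing Along the Supporting Divisor}\label{FiltrationSect}

Since $e>0$, the map $M\to K$ is nonzero. Let $D=\sum m_pp$ be its divisor of zeros. By Proposition \ref{Semistable}, it has degree $d\leq g-2$. The quotient map $v:\cE\to\cE/M=\cO(D)$ sends $d\tau$ to $1$. We regard $v$ as a derivation of $F$ that extends $d/d\tau$. If $x$ is a local parameter at $p$, then $v(x)$ has a pole of order exactly $m_p$ when $m_p>0$, and is regular otherwise. For $\alpha=A\,dt+B\,d\tau$, put
$$y_\alpha=v(\alpha)=B+bA,\qquad b=v(t).$$
For $\alpha\in U_\KK$, formula (\ref{GM}) becomes
\begin{equation}\label{Lie}
(\nabla\alpha)|_X=\big(\partial_\tau A+\partial_t(bA)-\partial_ty_\alpha\big)\,dt .
\end{equation}
Note that $y_\alpha$ is regular at $p$ if and only if $\alpha|_X$ vanishes to order at least $m_p$ at $p$.

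Let $\bar W=\{y_\alpha:\alpha\in W\}\subset H^0(D)$ and $\rho=\dim\bar W-1$. If $\rho=0$, then the forms $\alpha-y_\alpha d\tau$, for $\alpha\in U$, are closed and lie in $M$. Lemma \ref{CdF} then contradicts (\ref{Standing}). So $\rho\geq1$. Let $D'\leq D$ be the polar divisor of a general element of $\bar W$, let $d'$ be its degree, and let $Z$ be its reduced support. For the rest of the proof we put
$$V=H^0(D'),\qquad r=\dim V-1\geq\rho .$$
The system $V$ is base point free. Define
$$T=\sum_{p\in Z}(m_p+1)p,\qquad M_l=K-D-lT,\qquad P_0=K,\qquad P_{l+1}=M_l-Z .$$
We regard $H^0(K-N)$ as the space of forms vanishing on $N$. This gives a filtration of $H^0(K)$ by the chain $P_0\geq M_0\geq P_1\geq M_1\geq\cdots$, in which $P_l\geq M_l+D'$. Put $U(L)=U_\KK\cap H^0(L)$ and
$$x_l=h(P_l)-h(M_l),\qquad f_l=h(M_l)-h(P_{l+1}),\qquad c_l=\dim U(P_l)/U(M_l).$$

\begin{lemma}\label{Lowering}
For $l\geq 1$, the operator $\nabla$ maps $U(P_l)$ to $U(P_{l-1})$, and it lowers the order at each $p\in Z$ by exactly $m_p+1$. For $l\geq0$, the map $\alpha\mapsto y_{\nabla^l\alpha}$ induces a linear injection $U(P_l)/U(M_l)\to\bar W/\KK$. In particular, $c_l\leq\min(\rho,x_l)$ and $c_0=\rho$.
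\end{lemma}

\begin{proof}
No $y_\alpha$ has a pole outside $Z$. So all forms in $U_\KK$ vanish to order at least $m_p$ at every $p\notin Z$, and only the points of $Z$ matter. Let $\alpha\in U(P_l)$ with $l\geq 1$. Then $y_\alpha\in\KK$. At $p\in Z$ take $t=x$, and write $A=ax^s+\cdots$ and $b=\beta x^{-m_p}+\cdots$ with $a\beta\neq0$. Here $s\geq l(m_p+1)$. By (\ref{Lie}), the leading term of $\nabla\alpha$ is $(s-m_p)a\beta\,x^{s-m_p-1}dx$, which proves the first claim.

It follows that $y_{\nabla^l\alpha}\in\KK$ exactly when $\alpha\in U(M_l)$. The map is $\KK$-linear modulo $\KK$ by the Leibniz rule, because $y_{\nabla^j\alpha}\in\KK$ for $j<l$.
\end{proof}

Put $G(L)=h(L)-h(L-D')$. This is the dimension of $H^0(L)|_\Gamma$ for a general member $\Gamma$ of $V$. Hence $G(L-N)\leq G(L)$ for $N$ effective, and $G(L)=0$ only if $h(L)=0$. Since $Z\leq D'$ and $P_l\geq M_l+D'$, we have
\begin{equation}\label{Basic}
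f_l\leq G(M_l)\leq G(M_l+D')\leq x_l,\qquad x_l\geq G(P_l),\qquad G(K)=d'-r .
\end{equation}
Moreover, $g=\sum(x_l+f_l)$ and $u\leq\sum(c_l+f_l)$. Using $f_l\leq x_l$, we get
\begin{equation}\label{Count}
k\geq\sum_l(x_l-c_l),\qquad u\leq k+2\sum_lc_l .
\end{equation}

\section{The Birational Case}

\begin{proposition}\label{Birational}
The map defined by $V$ is not birational.
\end{proposition}

\begin{proof}
Assume that it is. Then $s=r-1\geq1$. Since $G(K)<d'$, Lemma \ref{Products}(2) shows that $G(L+D')\geq G(L)+s$ whenever $G(L)>0$ and $L+D'\leq K$. Put $a_l=G(M_l)$. Then
\begin{equation}\label{Growth}
x_l\geq a_l+s\ \text{ if }a_l>0,\qquad h(M_l)\leq\sum_{j\geq0}\max(a_l-js,0).
\end{equation}
Let $l$ be the least index with $a_l\leq 2s+1$. Bounding $\dim U(M_l)$ by $h(M_l)$ gives
$$-4\geq 2g-3u\geq\sum_{i<l}\sigma_i+\theta,$$
where $\sigma_i=2x_i-3c_i-f_i$ and $\theta=2x_l-3c_l-h(M_l)$. Recall that $c_i\leq\min(s+1,x_i)$ and $f_i\leq a_i$. For $i<l$ we get $\sigma_i\geq a_i-s-3\geq s-1\geq0$. By (\ref{Growth}),
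$$\theta\geq\begin{cases}-s-2&\text{if }a_l\leq s,\\ -3&\text{if }s<a_l\leq2s,\\ -4&\text{if }a_l=2s+1.\end{cases}$$
In the last case, equality requires $x_l=3s+1$, $c_l=r$ and $h(M_l)=3s+3$.

Suppose that $l\geq1$. Then $\sigma_{l-1}+\theta\leq-4$ forces $s=1$, $a_{l-1}=4$, $a_l=3$ and $\theta=-4$. So $x_l=4$ and $h(M_l)=6$, while $h(M_{l-1})\leq 10$ by (\ref{Growth}). Hence $f_{l-1}=0$ and $\sigma_{l-1}\geq4$, a contradiction.

So $l=0$. Since $d\leq g-2$, Riemann-Roch gives $h(M)\geq r+2$, and thus $a_0>s$ by (\ref{Growth}). Therefore $a_0=2s+1$ and $\theta=-4$. Now $x_0=3s+1\leq G(M+D')$, so $h(M+D')=g$. As $K$ has no base points, $D=D'$. It follows that $d=x_0+r=4r-2$ and $g=x_0+h(M)=6r-2$. Equality in (\ref{Growth}) shows that $M-2D=K-3D$ has a section. Its degree is zero, so $M\cong\cO(2D)$. Since $h(M)=3r$, Lemma \ref{Products}(2) gives $VV=H^0(2D)$.

Finally, $c_0=r$ means that every section of $\cO(D)$ lifts to $\cE$. So the class of the extension $0\to M\to\cE\to\cO(D)\to0$, which lies in $H^1(M-D)=H^0(2D)^*$, annihilates $VV$. Hence $\cE\cong\cO(2D)\oplus\cO(D)$, and $H^0(\cE)=V\cdot\Hom(\cO(D),\cE)$. This contradicts Lemma \ref{Residue}.
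\end{proof}

\section{Coverings}\label{CoverSect}

By Proposition \ref{Birational}, $V$ generates a subfield $F_0=\KK(Y)$ of index $n\geq2$. Let $\pi:X\to Y$ be the covering. Choose a maximal proper subfield $F_1=\KK(Y_1)$ of $F$ containing $F_0$, and let $n_1\leq n$ be its index. Write $U=U_{Y_1}\oplus U'$. Note that $\bar W\subset F_1$. We distinguish two cases according to whether the derivation $v$ descends to $Y_1$.

\subsection{The Derivation Descends}

\begin{proposition}\label{Descending}
The derivation $v$ does not preserve $F_1$.
\end{proposition}

\begin{proof}
Assume that it does, and let $g_1$ be the genus of $Y_1$. For $t\in F_1$ we have $b\in F_1$. So for $\alpha\in U'_\KK$ we get $n_1y_\alpha=\tr B+b\tr A=0$.

Intersect the filtration of Section \ref{FiltrationSect} with the forms of trace zero, which have dimension $g-g_1$. Call the resulting jumps $x_l'$ and $f_l'$. The operator $\nabla$ preserves $U'_\KK$. By Lemma \ref{Lowering}, $U'_\KK$ therefore has no jump between $P_l$ and $M_l$, and $\dim_\CC U'\leq\sum f_l'$. Multiplication by an element of $\bar W$ with polar divisor $D'$ preserves the forms of trace zero, and it embeds $H^0(M_l)/H^0(M_l-D')$ in $H^0(M_l+D')/H^0(M_l)$. Hence $f_l'\leq x_l'$, and
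$$u\leq u(Y_1)+\frac{g-g_1}{2}.$$
If $g_1\leq 3$, then $3u(Y_1)\leq 2g_1+3$ trivially. If $g_1\geq 4$ and $Y_1$ is not constant, the same inequality holds by the minimality of $g$. In both cases $3u\leq 2g+3$, a contradiction.

So $Y_1$ is constant with $g_1\geq 4$. Take for $t$ a function on the underlying complex curve, and for $U_{Y_1}$ the holomorphic forms $A\,dt$ on that curve. Then $\bar W$ is spanned by $1$ and the functions $bA$. As $\rho\geq1$, we have $b\neq0$. So $H^0(D)$ contains a system whose moving part is the pullback of the canonical system of $Y_1$. Thus $4g_1-4\leq d\leq g-2$, and $u\leq(g+g_1)/2\leq(5g+2)/8$. This contradicts (\ref{Standing}).
\end{proof}

\subsection{The Derivation Does Not Descend}

For $t\in F_1\setminus\KK$ we now have $b\notin F_1$, so $F=F_1(b)$. If $\alpha\in U_{Y_1}$, then $A$, $B$ and $B+bA$ all lie in $F_1$, so $A=0$. Hence $U=U'$ has trace zero over $F_1$, and therefore also over $F_0$. We use this twice, first at a general fiber and then at a fiber over a pole.

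\begin{lemma}\label{GeneralFiber}
We have $u\leq(n_1-1)\rho+n_1(n_1-1)/2$. If equality holds, then for suitable $q\in Y_1$ the forms in $H^0(M)$ that vanish to order $\rho+1$ along the fiber over $q$ span an $F_1$-space of dimension at least $n_1-2$.
\end{lemma}

\begin{proof}
Choose $q\in Y_1$ with $t(q)\in\CC$, outside a finite set. We may assume that the fiber over $q$ is reduced and disjoint from $D$, and that $t-t(q)$ is a local parameter at its points. We may also assume that $b$ takes distinct finite values $b_1,\ldots,b_{n_1}$ there, and that $\bar W$ has vanishing orders $0,\ldots,\rho$ at $q$. Consider the forms in $U_\KK$ that vanish to order at least $i$ along the fiber. Let $\Lambda_i\subset\KK^{n_1}$ be the space of their coefficient vectors of $(t-t(q))^i\,dt$. Then $u=\sum\dim\Lambda_i$, and $\sum_ja_j=0$ for all $a\in\Lambda_i$.

Let $i>\rho$, and let $\alpha$ be such a form, with coefficient vector $a$. The function $n_1y_\alpha=\tr(bA)$ vanishes to order greater than $\rho$ at $q$, so it is zero. Thus $\alpha\in H^0(M)$ and $\sum b_ja_j=0$. Since $t(q)$ is constant, $\partial_\tau A$ vanishes to order at least $i$. So (\ref{Lie}) shows that $(b_ja_j)_j\in\Lambda_{i-1}$. By induction, $\sum_jb_j^\mu a_j=0$ for $0\leq\mu\leq i-\rho$. Hence $\dim\Lambda_i\leq\max(n_1-1-(i-\rho),0)$, and
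$$u\leq(\rho+1)(n_1-1)+(n_1-1)(n_1-2)/2 .$$
This is the stated bound. Equality forces $\dim\Lambda_{\rho+1}=n_1-2$.
\end{proof}

Let $J$ be the largest index with $c_J\neq0$.

\begin{lemma}\label{PolarFiber}
For $1\leq l\leq J-1$ we have $x_l\geq(J-l)r+1$.
\end{lemma}

\begin{proof}
Take $\alpha\in U(P_J)\setminus U(M_J)$ and put $\alpha_j=\nabla^j\alpha$ for $0\leq j\leq J$. We claim that the restrictions of $\alpha_0,\ldots,\alpha_J$ are independent over $F_0$.

The function $y_{\alpha_J}\in F_0$ has a pole, of order $\nu\geq1$, at some $q\in Y$. Let $t$ be a local parameter at $q$, and expand everything in Puiseux series in $t$ on the $n$ sheets over $q$. Suppose that the sheet $i$ passes through the point $p\in Z$, with ramification index $e_p$. On this sheet
$$b=\beta_it^{1-\gamma_i}+\cdots,\qquad\beta_i\neq0,\qquad\gamma_i=(m_p+1)/e_p>\nu .$$
By Lemma \ref{Lowering}, the leading term of $\alpha_j$ is $a_{j,i}\,t^{(J+1-j)\gamma_i-\nu-1}dt$ with $a_{j,i}\neq0$. The product $\beta_ia_{J,i}$ is the leading coefficient of $y_{\alpha_J}$, so it does not depend on $i$. By (\ref{Lie}), $a_{j+1,i}=((J-j)\gamma_i-\nu)\beta_ia_{j,i}$ for $j<J$.

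Let $I$ be the set of sheets on which $\gamma_i$ is minimal. The vector $(a_{j,i})_{i\in I}$ is then a nonzero multiple of $(\beta_i^{-(J+1-j)})_{i\in I}$. The terms of lowest order in $\tr\alpha_j=0$ give
$$\sum_{i\in I}\beta_i^{-\mu}=0,\qquad 1\leq\mu\leq J+1 .$$
By the Vandermonde determinant, the $\beta_i$ with $i\in I$ take more than $J+1$ distinct values. So the $J+1$ vectors $(a_{j,i})_{i\in I}$ are independent. A relation over $F_0$ among the $\alpha_j$ would give a relation among these vectors, by taking terms of lowest order on the sheets in $I$. This proves the claim.

Now $H^0(M_l)$ contains $\alpha_0,\ldots,\alpha_{J-l-1}$, and $H^0(P_l)$ contains $VH^0(M_l)$ and $\alpha_{J-l}$. If $\rk H^0(M_l)>J-l$, then $x_l\geq(J-l+1)r$ by Lemma \ref{Products}(1). Otherwise the rank is $J-l$, the form $\alpha_{J-l}$ lies outside $F_0H^0(M_l)$, and the same lemma gives $x_l\geq(J-l)r+1$.
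\end{proof}

\begin{proposition}\label{NotDescending}
The standing assumption is contradictory.
\end{proposition}

\begin{proof}
The system $V$ comes from a system of degree $r+\varepsilon$ on $Y$, where $\varepsilon\geq0$, and $\varepsilon=0$ only if $Y\cong\mathbb{P}^1$. So $d'=n(r+\varepsilon)$. If $n=2$, Lemma \ref{GeneralFiber} gives $u\leq r+1\leq d/2+1\leq g/2$, contrary to (\ref{Standing}). Let $n\geq3$. By (\ref{Basic}), (\ref{Count}) and Lemma \ref{PolarFiber},
\begin{equation}\label{kBound}
k\geq(n-2)r+n\varepsilon+\kappa,
\end{equation}
where $\kappa=(J-1)+(J-1)(J-2)r/2$ if $J\geq1$, and $\kappa=0$ if $J=0$. We combine (\ref{kBound}) and $u\geq2k+4$ with two upper bounds for $u$. The bound $u\leq k+2(J+1)r$ from (\ref{Count}) gives
\begin{equation}\label{First}
(n-2)r+\kappa+4\leq2(J+1)r .
\end{equation}
The bound $u\leq(n-1)r+n(n-1)/2$ from Lemma \ref{GeneralFiber} gives
\begin{equation}\label{Second}
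(n-3)r+2n\varepsilon+2\kappa+4\leq n(n-1)/2 .
\end{equation}
In particular, $n\geq4$.

\begin{itemize}
\item Let $J\geq3$. Since $2J+2-(J-1)(J-2)/2\leq7$, inequality (\ref{First}) gives $(9-n)r\geq6$. So $n=4,5,6,7,8$ and $r\geq2,2,2,3,6$, respectively. Since $\kappa\geq r+2$, inequality (\ref{Second}) gives $(n-1)r+8\leq n(n-1)/2$. This fails in all five cases.
\item Let $J=2$. Then $(8-n)r\geq5$ and $(n-3)r+6\leq n(n-1)/2$. The only solutions are $(n,r)=(5,2)$ and $(6,3)$.
\item Let $J\leq1$. Then $(6-n)r\geq4$ and $(n-3)r+4\leq n(n-1)/2$. The only solution is $(n,r)=(4,2)$.
\end{itemize}

In the three remaining cases $\kappa\leq 1$, and (\ref{Second}) is an equality with $\varepsilon=0$. So $Y\cong\mathbb{P}^1$, $n_1=n$, $\rho=r$, and equality holds both in (\ref{kBound}) and in Lemma \ref{GeneralFiber}. Let $Q$ be a fiber of $\pi$. Then $D'\sim rQ$, and Lemma \ref{GeneralFiber} gives $\rk H^0(M-D'-Q)\geq n-2$. For every line bundle $L$ we have $h(L)-h(L-Q)=\rk H^0(L)$, as one sees by taking $Q$ general. Since $r\geq2$, (\ref{Basic}) gives
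$$x_1\geq G(M-Z)\geq G(M-D')\geq h(M-D')-h(M-D'-2Q)\geq2(n-2).$$
By (\ref{Count}), $k\geq(n-2)r+2(n-2)-r$. In all three cases $2(n-2)-r\geq2>\kappa$. This contradicts equality in (\ref{kBound}).
\end{proof}

\section{The Main Theorem and Its Sharpness}\label{MainSect}

We first record the examples. They appear in \cite{Moller,FMZ}, and unitary summands of such cyclic covers were studied in \cite{CD,Lu}.

\begin{lemma}\label{Examples}
Let $N\geq6$ be divisible by $3$. The curves $w^N=z(z-1)(z-\tau)$ form a non-isotrivial family of genus $g=N-2$, with $\dim\bigcap_\tau H^{1,0}(X_\tau)\geq(2g+1)/3$ locally in $\tau$. If $N$ is even, the family is a Teichm\"uller curve.
\end{lemma}

\begin{proof}
The covering is totally ramified over $0,1,\tau$ and has three points over $\infty$, so $g=N-2$. The family is not isotrivial because a curve of genus at least two has finitely many automorphisms. The forms $z^a\,dz/w^i$ with $a\geq0$ and $(a+1)N/3<i<N$ are a basis of holomorphic forms. So the $i$-th eigenspace of the deck group in $H^{1,0}$ has dimension $0$ for $i\leq N/3$, dimension $1$ for $N/3<i\leq2N/3$, and dimension $2$ for $i>2N/3$. For $i\geq2N/3$ the conjugate eigenspace contains no holomorphic form. Hence the $i$-th eigenspace of $H^1(X_\tau,\CC)$, which is constant, has type $(1,0)$. These eigenspaces have total dimension $2N/3-1=(2g+1)/3$.

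If $N$ is even, $dz/w^{N/2}$ is the pullback of the holomorphic form on the Legendre curve, under a covering branched only over points of order at most two. It therefore generates the family as a Teichm\"uller curve.
\end{proof}

\begin{proof}[Proof of Theorems \ref{MainFamily} and \ref{MainDisc}]
By Proposition \ref{NotDescending}, every non-constant curve $X$ over $\KK$ of genus $g\geq2$ satisfies $3u(X)\leq2g+3$. Consider a family as in Theorem \ref{MainFamily}, and choose a holomorphic section near $\tau=0$. A class in $\bigcap_\tau H^{1,0}(X_\tau)$ is represented on each fiber by a holomorphic form. Integrate these forms along the fibers, starting from the section. The result is a multivalued holomorphic function on the total space with constant periods. Its differential is a closed section of $\cE$ that restricts to the given class, cf. \cite{PT}. Hence $\dim\bigcap_\tau H^{1,0}(X_\tau)\leq u(X)\leq 2g/3+1$.

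The family over a Teichm\"uller disc is not isotrivial, so the bound in Theorem \ref{MainDisc} follows by Lemma \ref{ForniLemma}. For $g\equiv1\pmod3$ we have $\lfloor2g/3\rfloor+1=(2g+1)/3$, so Lemma \ref{Examples} gives sharpness in both theorems.
\end{proof}

\begin{corollary}\label{Fibrations}
Let $f:S\to B$ be a non-isotrivial fibration of a projective surface by curves of genus $g\geq2$. Let $q_f$ be its relative irregularity, and let $u_f$ be the rank of the flat unitary summand of $f_*\omega_{S/B}$. Then $q_f\leq u_f\leq2g/3+1$.
\end{corollary}

\begin{proof}
The trivial summand of rank $q_f$ lies in the unitary summand. Over a disc of regular values, the unitary summand is spanned by sections that are flat for the Gauss-Manin connection \cite[Section 2]{GST}. Apply Theorem \ref{MainFamily}.
\end{proof}

\begin{corollary}\label{TwoExponents}
If an ergodic $\splin$-invariant probability measure on a stratum in genus $g\geq3$ has $\lambda_3=0$, then $g\leq9$.
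\end{corollary}

\begin{proof}
Decompose $H^1$ over the support of the measure into irreducible flat pieces compatible with the Hodge structure. By Filip \cite[Theorem 1.1 and Section 1.2]{Filip}, the piece carrying $\lambda_1$ has no zero exponents. Also, a piece with both zero and nonzero exponents comes from $\mathrm{SU}(p,q)$ in the standard representation or an exterior power, or from $\mathrm{SO}^*(2n)$ with $n$ odd. Each such piece has at least two positive exponents, so none occurs here. On a piece whose exponents all vanish, the Hodge norm is constant along Teichm\"uller discs by the Kontsevich-Forni formula \cite{ForniDev}. The other pieces have total rank at most four. So $k\leq2$, and Theorem \ref{MainDisc} applies.
\end{proof}

The examples suggest the following refinement, which we have not proved. For $k=1$ it is the theorem of \cite{Moller,Au1,Au2,AN}.

\begin{conjecture}
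If the Forni subspace of a Teichm\"uller disc in genus $g$ has codimension $2k$, then $g\leq3k+1$.
\end{conjecture}

\end{document}
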